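\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathcal{F}}
\def\U{\mathcal{U}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\def\V{\mathcal{V}}
\def\Spec{\operatorname{Spec}}
\def\re{\operatorname{Re}}

\title{\bf An example of a smooth convex domain on which the Lane--Emden spectrum is not discrete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $q>2$ which is not an even integer, we construct a smooth, strictly convex
planar domain on which the $q$-spectrum of the Dirichlet Laplacian has a finite
accumulation point. For even $q$, the spectrum is discrete on every bounded planar open set.
\end{abstract}

\section{\bf Introduction}

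Let $\Omega$ be a bounded open set in Euclidean space and let $q>1$ be smaller than the
critical Sobolev exponent. A number $\lambda$ is called a $q$-eigenvalue of $\Omega$ if
$$-\Delta w=\lambda\|w\|_{L^q}^{2-q}|w|^{q-2}w$$
has a nonzero solution $w\in H^1_0(\Omega)$. These numbers are the critical values of
$\int_\Omega|\nabla w|^2$ on the unit sphere of $L^q(\Omega)$. They form the $q$-spectrum
$\Spec(\Omega;q)$. When $q\neq2$, a suitable multiple $U$ of $w$ solves the Lane--Emden problem
\begin{equation}\label{LE}
-\Delta U=|U|^{q-2}U\quad\text{in }\Omega,\qquad U=0\quad\text{on }\partial\Omega,
\end{equation}
whose energy functional is
$$I(U)=\frac12\int_\Omega|\nabla U|^2-\frac1q\int_\Omega|U|^q.$$
The eigenvalue and the energy determine each other:
\begin{equation}\label{lambda}
\lambda=\Big(\frac{2q}{q-2}\,I(U)\Big)^{\frac{q-2}{q}}.
\end{equation}

For $q=2$, the spectrum is a sequence tending to infinity, and all of it is obtained by
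min-max. For $q\neq2$, the spectrum is still closed, and Lusternik--Schnirelmann theory still
gives a sequence of eigenvalues tending to infinity. This leaves two problems, for which we
refer to the survey of Brasco and Franzina \cite{BF2}. The first is whether $\Spec(\Omega;q)$ is
discrete when $\Omega$ is a well-behaved set. The second is whether, on such a set, it
consists only of the Lusternik--Schnirelmann eigenvalues.

Let us recall what is known. For $1<q<2$, Brasco and Franzina \cite{BF1} showed that both
properties can fail on disconnected sets. Their non-discrete example has infinitely many
components. In the other direction, the critical values of a real-analytic functional with
Fredholm gradient are locally constant on its critical set \cite{FNSS,Simon}. The functional $I$ is
analytic when $q$ is an even integer. For other exponents, Feireisl and Simondon \cite{FS} extended the
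\L ojasiewicz--Simon method to nonnegative solutions, but it is not available for
sign-changing solutions in general. As far as we know, for $q>2$ no smooth domain with non-discrete spectrum has
been found.

Critical values can be made to accumulate when one is free to choose a smooth coefficient. It is
enough that the energy along a one-parameter family of maps be a flat, oscillating function. Li and Wang
\cite{LW} do this for harmonic spheres by placing such a function in the target metric, and
Pol\'a\v cik and Simondon \cite{PS} use smooth $x$-dependent nonlinearities to obtain
non-convergent solutions of heat equations. Problem \eqref{LE} has no free coefficient. Only the
boundary can be varied, and for even $q$ no choice of boundary has the desired effect.

In this paper we answer both problems in the negative for every $q>2$ which is not an even integer.
We construct a smooth, strictly convex planar domain, as close to the disc as we
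like, on which \eqref{LE} has infinitely many energy levels in a bounded interval (Theorem \ref{main}).
Together with the analytic case (Theorem \ref{even}), this gives the following for $q>2$:
\begin{center}
{\it the $q$-spectrum is discrete on all smooth bounded planar domains\\
if and only if $q$ is an even integer.}
\end{center}
We do not treat higher dimensions, nor domains with real-analytic boundary.

The construction starts from a circle of sign-changing solutions on the disc. As one moves along
this circle, the endpoints of the nodal line slide along the boundary. A perturbation of the
boundary concentrated at scale $\rho$ near these endpoints changes the reduced energy by a multiple
of $\rho^{2q+2}\sin(\pi q/2)$. The loss is a fixed power of $\rho$. Hence, as in the proof of Borel's
lemma, we can prescribe high derivatives of the reduced energy by perturbations that are small in lower norms.

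\section{\bf The Lane--Emden equation on the disc}

Fix $q>2$ and $0<\alpha<\min\{1,q-2\}$. Let $D\subset\C$ be the unit disc, with coordinate
$z=x_1+ix_2$ and polar angle $\vartheta$. Put $D^+=D\cap\{x_2>0\}$ and $D^r=D\cap\{x_1>0\}$.
Unless a variable is named, a function is called odd if $u(-z)=-u(z)$ and even if $u(-z)=u(z)$.

Let $u_0$ be a positive minimizer of $\|\nabla u\|_{L^2}/\|u\|_{L^q}$ on $H^1_0(D^+)$, multiplied by a
constant so that it solves \eqref{LE}. By circular symmetrization \cite{PSz}, we may take it even in
$x_1$ and nondecreasing in $\vartheta$ for $0<\vartheta<\pi/2$. Extend it oddly in $x_2$.
Then $u_0\in C^{3,\alpha}(\overline D)$ is an odd solution of \eqref{LE} on $D$. Set
$$L=-\Delta-(q-1)|u_0|^{q-2},\qquad Y=\partial_\vartheta u_0 .$$
We have $LY=0$, $Y\geq0$ in $D^r$, $Y\not\equiv0$, and $Y=0$ on $\partial D^r$. The strong maximum principle and
Hopf's lemma give
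\begin{equation}\label{hopf}
\partial_\nu u_0<0\ \text{ on }\partial D^+\setminus\{\pm1\},\qquad
Y>0\ \text{ in }D^r,\qquad \partial_\nu Y(1)<0.
\end{equation}
The second part of the following proof adapts an argument of Lin \cite{Lin}.

\begin{lem}\label{kernel}
Every odd $v\in H^1_0(D)$ with $Lv=0$ is a multiple of $Y$.
\end{lem}

\begin{proof}
The potential of $L$ is even in both variables. So it suffices to treat separately the part of $v$ that is odd in
$x_1$ and the part that is even in $x_1$. Since $Y>0$ in $D^r$, zero is the first Dirichlet eigenvalue of $L$ on
$D^r$, and it is simple. Hence the first part is a multiple of $Y$.

Now suppose that $v\not\equiv0$ is even in $x_1$, and therefore odd in $x_2$. It is a Dirichlet
eigenfunction of $L$ on $D^+$. Minimality of $u_0$ implies that $L$ has only one negative eigenvalue
on $D^+$. By Courant's theorem, $v$ has exactly two nodal domains in $D^+$.

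Put $g=\partial_\nu v\,\partial_\nu u_0$ on $\partial D^+$. At a point where $g\neq0$, the function $v$ has the
sign of $g$ just inside $D^+$. Let $\Gamma$ be the right half of $\partial D^+$, oriented from $0$ through $1$ to $i$.
There cannot be three points $p_1,p_2,p_3$, in this order in the interior of $\Gamma$, at which $g$ has alternating signs.
Otherwise one nodal domain would join $p_1$ to $p_3$, and the other would join $p_2$ to its mirror image.
This contradicts the Jordan curve theorem.

The functions $\partial_2u_0$ and $x\cdot\nabla u_0+\frac{2}{q-2}u_0$ are annihilated by $L$.
Green's formula with $v$ gives
\begin{equation}\label{green}
\int_{\partial D^+}g\,\nu_2=0,\qquad \int_{\partial D^+}g\,(x\cdot\nu)=0.
\end{equation}
The second identity says that $g$ has mean zero on the circular arc. By unique continuation, $g$ does
not vanish identically there, so it changes sign on the circular part of $\Gamma$. Replacing $v$ by $-v$ if necessary, we find
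$\vartheta_*\in(0,\pi/2)$ such that $g\leq0$ on the part of $\Gamma$ before $e^{i\vartheta_*}$ and $g\geq0$
on the part after it. The function $\nu_2-(x\cdot\nu)\sin\vartheta_*$ equals $-1$ on the diameter and
$\sin\vartheta-\sin\vartheta_*$ on the arc. Its product with $g$ is thus nonnegative and not identically zero.
This contradicts \eqref{green}.
\end{proof}

To work near the endpoints $\pm1$ of the nodal line, we use the conformal coordinate
$$z=\tanh(w/2),\qquad w=s+it\in S=\R\times(-\pi/2,\pi/2).$$
The nodal line becomes $\{t=0\}$, and $z\mapsto-z$ becomes $w\mapsto-w$. We use the same letter for a
function on $D$ and the corresponding function on $S$. Put
$$m=\Big|\frac{dz}{dw}\Big|^2=\frac1{(\cosh s+\cos t)^2},\qquad
\omega=x_2(1-|z|^2)=m\sin2t,\qquad r=|1-z^2|=2\sqrt m .$$
Thus $r$ is comparable to $e^{-|s|}$, and $\omega=4e^{-2|s|}\sin 2t+O(e^{-3|s|})$. Let
$C^{k,\alpha}_\gamma$ be the space of functions $f$ with $(\cosh s)^\gamma f\in C^{k,\alpha}(\overline S)$.
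We use the same notation for functions of $s\in\R$.

We recall a standard consequence of separation of variables and the Schauder estimates
(see \cite{Kon} for the general theory).

\begin{lem}\label{strip}
Let $u$ be a bounded function on $\overline S$ with $u=0$ on $\partial S$ and $\Delta_wu\in C^{0,\alpha}_{5/2}$.
Then there are constants $a_1,a_2$ such that, on $\{s\geq0\}$,
$$u-a_1e^{-s}\cos t-a_2e^{-2s}\sin2t\in C^{2,\alpha}_{5/2}.$$
\end{lem}

Define the Banach spaces
$$\Y=\{f\in C^{0,\alpha}_{5/2}: f\text{ odd}\},\qquad
\U=\R\omega\oplus\{u\in C^{2,\alpha}_{5/2}:u\text{ odd},\ u|_{\partial S}=0\},$$
and let $\U_0=\{u\in\U:u(s,0)\equiv0\}$. An odd function as in Lemma \ref{strip} belongs to $\U$ exactly
when $a_1=0$. Division by $\omega$ is a bounded operator from $\U_0$ to $C^{0,\alpha}(\overline S)$.

Since $u_0$ vanishes on the circle and on the diameter, we have $u_0=O(r^2)$. The Schauder estimates
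give $u_0\in C^{3,\alpha}_2$, and Lemma \ref{strip} gives $u_0\in\U_0$. The last inequality in \eqref{hopf}
shows that the coefficient of $\omega$ in $u_0$ is positive. Together with the first inequality, this yields
\begin{equation}\label{ratio}
C^{-1}\leq u_0/\omega\leq C\quad\text{on }\overline S .
\end{equation}
Lemma \ref{strip} also applies to $Y$, and in that case $a_1\neq0$ by \eqref{hopf}.

Fix an odd function $\chi\in C_c^\infty(S)$, supported in $\{|t|>\pi/4\}$, with $\int_S\chi Y\neq0$.
Integrals over $S$ are taken with respect to $ds\,dt$. Let $\mathcal L=mL=-\Delta_w-(q-1)m|u_0|^{q-2}$.

\begin{lem}\label{iso}
The map $(u,c)\mapsto\mathcal Lu-c\chi$ is an isomorphism from $\U\times\R$ onto $\Y$.
\end{lem}

\begin{proof}
The map is bounded, because $\Delta_w\omega\in C^{0,\alpha}_3$. Suppose $\mathcal Lu=c\chi$. Since
$\U\subset H^1_0(D)$, pairing with $Y$ gives $c=0$. By Lemma \ref{kernel}, $u$ is a multiple of $Y$.
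But $Y\notin\U$, so $u=0$.

Given $f\in\Y$, choose $c$ with $\int_S(f+c\chi)Y=0$. The function $(f+c\chi)/m$ is bounded on $D$.
By Lemma \ref{kernel} and the Fredholm alternative, $Lu=(f+c\chi)/m$ has an odd solution
$u\in H^1_0(D)\cap C^1(\overline D)$. Then $|u|+|\nabla_wu|\leq Cr$, and so $\Delta_wu\in C^{0,\alpha}_{5/2}$.
Subtracting a multiple of $Y$, we make the coefficient $a_1$ of $u$ vanish. Then $u\in\U$.
\end{proof}

\section{\bf The construction of the counter-example}

\subsection{Constructing the reduced energy}

Let $\X$ be the Banach space of even functions $\varphi\in C^{0,\alpha}(\overline D)$ which are harmonic in $D$.
Suppose that $\varphi\in\X$ is smooth on $\overline D$ and $|\nabla\varphi|<1$. Let $f_\varphi$ be the holomorphic function with
$$f_\varphi(0)=0,\qquad f_\varphi'(0)>0,\qquad |f_\varphi'|=e^\varphi .$$
It is smooth on $\overline D$, and $\re(1+zf_\varphi''/f_\varphi')>0$ there. Hence it maps $D$ conformally
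onto a smooth domain $\Omega_\varphi$ whose boundary has positive curvature. Under the substitution
$u=U\circ f_\varphi$, problem \eqref{LE} on $\Omega_\varphi$ becomes
\begin{equation}\label{weighted}
-\Delta u=e^{2\varphi}|u|^{q-2}u\quad\text{in }D,\qquad u\in H^1_0(D),
\end{equation}
and $I(U)$ becomes
$$I_\varphi(u)=\frac12\int_D|\nabla u|^2-\frac1q\int_De^{2\varphi}|u|^q .$$

The nonlinearity has only finitely many derivatives. To recover smooth dependence on $\varphi$, we
straighten the nodal line and keep its endpoints at $\pm1$. Fix an even function
$\kappa\in C_c^\infty(-\pi/4,\pi/4)$ with $\kappa(0)=1$. Let $\mathcal G$ be the space of odd functions
in $C^{2,\alpha}_{1/2}(\R)$. For small $h\in\mathcal G$, the map
$$\Psi_h(s,t)=(s,\,t+\kappa(t)h(s))$$
is a diffeomorphism of $\overline S$. It commutes with $w\mapsto-w$ and is the identity for $|t|\geq\pi/4$.

\begin{lem}\label{reduction}
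There are a ball $\mathcal O\subset\X$ centered at $0$ and a real-analytic map
$$\mathcal O\to\U_0\times\mathcal G\times\R,\qquad\varphi\mapsto(v[\varphi],h[\varphi],c(\varphi)),$$
with value $(u_0,0,0)$ at $0$, such that $u[\varphi]=v[\varphi]\circ\Psi_{h[\varphi]}^{-1}$ belongs to
$H^1_0(D)$ and solves
\begin{equation}\label{forced}
-\Delta u=e^{2\varphi}|u|^{q-2}u+c(\varphi)\chi/m\quad\text{in }D.
\end{equation}
Uniformly for $\varphi\in\mathcal O$, we have $C^{-1}\leq v[\varphi]/\omega\leq C$ and
\begin{equation}\label{corner}
u[\varphi]=a(\varphi)\,\omega+O(r^{5/2}),
\end{equation}
where $a$ is continuous and positive.
\end{lem}

\begin{proof}
Writing $u=v\circ\Psi_h^{-1}$, we define
$$\mathcal E(v,h,c,\varphi)=(-\Delta_wu)\circ\Psi_h-\big((me^{2\varphi})\circ\Psi_h\big)\,|v|^{q-2}v-c\chi .$$
We claim that $\mathcal E$ is an analytic map into $\Y$ near $(u_0,0,0,0)$. We check each factor.

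The first term is a second order operator applied to $v$. Its coefficients are rational functions of
$h,h',h''$, and they differ from those of $-\Delta_w$ by elements of $C^{0,\alpha}_{1/2}$. Since
$\U_0\subset C^{2,\alpha}_2$ and $\Delta_w\U_0\subset\Y$, this term is analytic with values in $\Y$.

Next, by \eqref{ratio}, for $v$ near $u_0$ in $\U_0$ we have
$$|v|^{q-2}v=|\omega|^{q-2}\omega\cdot(v/\omega)^{q-1}.$$
The last factor is an analytic function of $v$ in the Banach algebra $C^{0,\alpha}(\overline S)$, and
$m|\omega|^{q-2}\omega\in C^{0,\alpha}_{2q}$.

Finally, $G=2\varphi+\log m$ is harmonic on $S$. Its gradient is bounded by $C(1+\|\varphi\|_\X)$ on
$\{|t|\leq\pi/3\}$. The Cauchy estimates give
$$\|\partial_t^kG\|_{C^1(\{|t|\leq\pi/4\})}\leq C^kk!\,(1+\|\varphi\|_\X),\qquad k\geq1.$$
Therefore
$$\frac{(me^{2\varphi})\circ\Psi_h}{m}=\exp\Big(2\varphi+\sum_{k\geq1}\frac{(\kappa h)^k}{k!}\,\partial_t^kG\Big)$$
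is analytic in $(h,\varphi)$ with values in $C^{0,\alpha}(\overline S)$. This proves the claim.

We have $\mathcal E(u_0,0,0,0)=0$, and the derivative there with respect to $(v,h,c)$ is
$$(\dot v,\dot h,\dot c)\longmapsto\mathcal L(\dot v-\kappa\dot h\,\partial_tu_0)-\dot c\chi .$$
The map $(\dot v,\dot h)\mapsto\dot u=\dot v-\kappa\dot h\,\partial_tu_0$ is an isomorphism from
$\U_0\times\mathcal G$ onto $\U$. Indeed, its inverse is determined by
$\dot h(s)=-\dot u(s,0)/\partial_tu_0(s,0)$. Here $\dot u(\cdot,0)\in C^{2,\alpha}_{5/2}$, while
$\partial_tu_0\in C^{2,\alpha}_2$ and $\partial_tu_0(s,0)\geq C^{-1}e^{-2|s|}$ by \eqref{ratio}.

Lemma \ref{iso} and the analytic implicit function theorem now give the required map. Equation
\eqref{forced} is $\mathcal E=0$, since $\Psi_h$ is the identity on the support of $\chi$. For \eqref{corner},
let $a(\varphi)$ be the coefficient of $\omega$ in $v[\varphi]$, and note that
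$\omega\circ\Psi_h^{-1}-\omega=O(r^{5/2})$.
\end{proof}

Define the reduced energy by
$$\F(\varphi)=I_\varphi(u[\varphi]).$$
After the change of variables $\Psi_h$, the same formulas show that $\F$ is analytic on $\mathcal O$.
Shrinking $\mathcal O$, we may assume that each derivative of $\F,v,h,c$ is bounded on $\mathcal O$.
The map $\varphi\mapsto u[\varphi]$ is $C^1$ into $H^1_0(D)$, and $u[\varphi]=v[\varphi]$ on the support
of $\chi$. Hence \eqref{forced} gives
\begin{equation}\label{dF}
d\F(\varphi)\psi=-\frac2q\int_D\psi\,e^{2\varphi}|u[\varphi]|^q+c(\varphi)\,\ell(\varphi)\psi,\qquad
\ell(\varphi)\psi=\int_S\chi\;dv[\varphi]\psi .
\end{equation}

Let $\V$ be the set of $\varphi\in\X\cap C^\infty(\overline D)$ with $\|\varphi\|_{C^2}<\varepsilon_0$, where
$\varepsilon_0>0$ is small. For $\varphi\in\V$ and $\theta\in\R$, put
$$\varphi_\theta(z)=\varphi(e^{i\theta}z),\qquad F_\varphi(\theta)=\F(\varphi_\theta).$$
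The curve $\theta\mapsto\varphi_\theta$ is smooth in $\X$. Thus $F_\varphi$ is a $C^\infty$ function of $\theta$.

\begin{lem}\label{critical}
If $\varepsilon_0$ is small enough, then for every $\varphi\in\V$ we have
$F_\varphi'(\theta)=B(\theta)\,c(\varphi_\theta)$, where $B$ is smooth and nowhere zero.
In particular, if $F_\varphi'(\theta)=0$, then $z\mapsto u[\varphi_\theta](e^{-i\theta}z)$ solves \eqref{weighted}
and has energy $F_\varphi(\theta)$.
\end{lem}

\begin{proof}
Let $u=u[\varphi_\theta]$. By \eqref{forced}, $u\in C^{2,\alpha}(\overline D)$. Multiply that equation
by $\partial_\vartheta u\in H^1_0(D)$ and integrate. The Dirichlet integral is invariant under rotations, so
$$\frac2q\int_D(\partial_\vartheta\varphi_\theta)\,e^{2\varphi_\theta}|u|^q
=c(\varphi_\theta)\int_S\chi\,\partial_\vartheta u .$$
Taking $\psi=\partial_\vartheta\varphi_\theta$ in \eqref{dF}, we obtain the formula with
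$$B(\theta)=-\int_S\chi\,\partial_\vartheta v[\varphi_\theta]+\ell(\varphi_\theta)\,\partial_\vartheta\varphi_\theta .$$
This is smooth in $\theta$, and it is close to $-\int_S\chi Y\neq0$ when $\varepsilon_0$ is small.
\end{proof}

\subsection{Prescribing the derivatives of $F_\varphi$}

For an integer $K>2q+2$, a number $\beta\in\C$ and $0<\rho<1$, define
$$\psi^\rho(z)=\re\Big[\beta\Big(\frac{2\rho}{2\rho+1-z^2}\Big)^K\Big].$$
This function is even and harmonic near $\overline D$. Since $\re(1-z^2)\geq0$ on $\overline D$, we have
\begin{equation}\label{psi}
|\nabla^k\psi^\rho(z)|\leq C_k\,\rho^K(\rho+|1-z^2|)^{-K-k}\leq C_k\,\rho^{-k}.
\end{equation}
In particular, for every $n$, the curve $\tau\mapsto\psi^\rho_{\rho\tau}$ has norm $O(\rho^{-1})$ in
$C^n([-1,1],\X)$.

We say that $\varphi\in\V$ is {\it $N$-flat} if $F_\varphi^{(k)}(0)=0$ for $1\leq k\leq N$.

\begin{lem}\label{response}
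Let $\varphi\in\V$ be $N$-flat, with $N>2q+3$. There is a constant $C_K>0$, depending on $\varphi$, $q$ and $K$, such that
$$\rho^{-2q-2}\,d\F(\varphi_{\rho\tau})\,\psi^\rho_{\rho\tau}\ \longrightarrow\
T(\tau):=C_K\sin\frac{\pi q}{2}\ \re\big[\beta(1-i\tau)^{2q+2-K}\big]$$
as $\rho\to0$, in $C^n([-1,1])$ for every $n$.
\end{lem}

\begin{proof}
We use \eqref{dF} with $\theta=\rho\tau$. By Lemma \ref{critical}, the smooth function $c(\varphi_\theta)$ is
$O(\theta^N)$. Hence $\tau\mapsto c(\varphi_{\rho\tau})$ is $O(\rho^N)$ in $C^n$. The second term of
\eqref{dF} is therefore $O(\rho^{N-1})=o(\rho^{2q+2})$ in $C^n$. It remains to study
$$P_\rho(\tau)=\rho^{-2q-2}\int_D\psi^\rho_\theta\,e^{2\varphi_\theta}|u[\varphi_\theta]|^q,\qquad\theta=\rho\tau .$$

First we bound its derivatives. Write $h_\theta=h[\varphi_\theta]$. Changing variables by $\Psi_{h_\theta}$, we get
$$P_\rho(\tau)=\rho^{-2q-2}\int_S\psi^\rho(Z_\theta(w))\,W_\theta(w)\,m|\omega|^q,$$
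where
$$Z_\theta=e^{i\theta}\tanh\frac{\Psi_{h_\theta}}2,\qquad
W_\theta=\frac{(me^{2\varphi_\theta})\circ\Psi_{h_\theta}}{m}
\Big(\frac{v[\varphi_\theta]}{\omega}\Big)^q(1+\kappa'h_\theta).$$
All $\theta$-derivatives of $Z_\theta$ and $W_\theta$ are bounded on $S$. The map $\Psi_h$ preserves $s$, and
$|\theta|\leq\rho$. Thus $\rho+|1-Z_\theta^2|$ is comparable to $\rho+r$. Each $\tau$-derivative
brings a factor $\rho$, so \eqref{psi} gives
$$|P_\rho^{(k)}(\tau)|\leq C_k\,\rho^{-2q-2}\int_S\frac{\rho^K\,r^{2q+2}}{(\rho+r)^K}
\leq C_k\int_0^\infty\frac{\xi^{2q+1}}{(1+\xi)^K}\,d\xi<\infty$$
for every $k$. By the Arzel\`a--Ascoli theorem, it now suffices to find the pointwise limit of $P_\rho$.

The integrand is even, so the points $1$ and $-1$ contribute equally. Near $1$, put $z=e^{i\rho\zeta}$ with
$\zeta=x+iy$ and $y>0$. By \eqref{corner},
$$\rho^{-2}u[\varphi_{\rho\tau}]\to2a(\varphi)\,xy,\qquad
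\psi^\rho_{\rho\tau}\to\re\big[\beta(1-i(\zeta+\tau))^{-K}\big].$$
We also have $|u[\varphi_\theta]|\leq Cr^2$. Dominated convergence, based on \eqref{psi}, gives
$$P_\rho(\tau)\to2e^{2\varphi(1)}(2a(\varphi))^q\,\re[\beta J(\tau)],\qquad
J(\tau)=\int_\R\int_0^\infty\frac{|x|^qy^q\,dy\,dx}{(1-i\tau-ix+y)^K}.$$
Let $b=1-i\tau$ and $K'=K-q-1$, and let $\mathrm B$ denote Euler's beta function. The inner integral equals
$\mathrm B(q+1,K')\,|x|^q(b-ix)^{-K'}$. Rotating the contour of integration, we obtain
$$\int_0^\infty x^q(b\mp ix)^{-K'}dx=e^{\pm i\pi(q+1)/2}\,\mathrm B(q+1,K'-q-1)\,b^{\,q+1-K'}.$$
Adding these two integrals gives
$$J(\tau)=-2\sin\frac{\pi q}2\cdot\frac{\Gamma(q+1)^2\,\Gamma(K-2q-2)}{\Gamma(K)}\,(1-i\tau)^{2q+2-K}.$$
The lemma follows.
\end{proof}

From now until the end of this section, we assume that $q$ is not an even integer. Then $\sin(\pi q/2)\neq0$.

\begin{lem}\label{jets}
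Let $\varphi\in\V$ be $N$-flat, with $N>4q+5$. Let $n>N$, let $2\leq j<N-2q-1$, and let $\delta>0$. There is
a compact set $\mathcal K\subset\V$, contained in a finite-dimensional space, with the following properties:
\begin{enumerate}
\item $\|\varphi'-\varphi\|_{C^j(\overline D)}<\delta$ for every $\varphi'\in\mathcal K$;
\item for any $b_{N+1},\dots,b_n\in[-1,1]$, there is an $N$-flat $\varphi'\in\mathcal K$ with
$F_{\varphi'}^{(k)}(0)=b_k$ for $N<k\leq n$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\sigma=K-2q-2$. Up to a nonzero factor independent of $k$ and $\beta$, the derivative $T^{(k)}(0)$ equals
$$\re(\beta i^k)\,\sigma(\sigma+1)\cdots(\sigma+k-1).$$
Suppose that real numbers $d_1,\dots,d_n$ satisfy $\sum_kd_kT^{(k)}(0)=0$ for all admissible $(K,\beta)$.
Then the polynomial $\sum_kd_ki^k\sigma(\sigma+1)\cdots(\sigma+k-1)$ has infinitely many roots, so all $d_k$ vanish.
We can therefore choose $n$ pairs $(K_l,\beta_l)$ such that the matrix
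$M=(T_l^{(k)}(0))_{1\leq k,l\leq n}$ is invertible. Let $\psi^{\rho,l}$ be the corresponding functions.

For $p\in\R^n$, put
$$\varphi'=\varphi+\rho^{N-2q-1}\sum_{l=1}^np_l\,\psi^{\rho,l}.$$
All estimates below are uniform for $p$ in a fixed ball. By \eqref{psi},
\begin{equation}\label{small}
\|\varphi'-\varphi\|_{C^j}=O(\rho^{N-2q-1-j})\to0 .
\end{equation}
The curve $\tau\mapsto(\varphi'-\varphi)_{\rho\tau}$ is $O(\rho^{N-2q-2})$ in $C^n([-1,1],\X)$.
Taylor's formula for $\F$ and Lemma \ref{response} give, in $C^n([-1,1])$,
$$F_{\varphi'}(\rho\tau)=F_\varphi(\rho\tau)+\rho^{N+1}\Big(\sum_lp_lT_l(\tau)+o(1)\Big)+O(\rho^{2N-4q-4}).$$
The last term is $o(\rho^{N+1})$, because $N>4q+5$.

Set $b_k=0$ for $k\leq N$. The $n$ equations $F_{\varphi'}^{(k)}(0)=b_k$ now take the form
\begin{equation}\label{system}
(Mp)_k+R_k(p,\rho)=\rho^{\,k-N-1}\big(b_k-F_\varphi^{(k)}(0)\big),\qquad1\leq k\leq n,
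\end{equation}
where $R$ is continuous in $p$ and tends to $0$ with $\rho$. The right side is zero for $k\leq N$. For $k>N$ it
is bounded independently of $\rho$ and of the $b_k$. Choose a closed ball in $\R^n$ which contains the image
under $M^{-1}$ of all these right sides, together with its unit neighborhood. For small $\rho$,
Brouwer's theorem gives a solution of \eqref{system} in this ball. Fix such a $\rho$, also so small that
\eqref{small} gives (1) and $\varphi'\in\V$. Let $\mathcal K$ be the image of the ball under $p\mapsto\varphi'$.
\end{proof}

\subsection{The counter-example}

\begin{theorem}\label{main}
Let $q>2$, and assume that $q$ is not an even integer. In every $C^\infty$ neighborhood of the unit disc there is a
smooth, strictly convex domain $\Omega$ on which \eqref{LE} has solutions $U_\infty,U_1,U_2,\dots$, each with
exactly two nodal domains, such that $U_j\to U_\infty$ in $H^1_0(\Omega)$ and the energies $I(U_j)$ are
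pairwise distinct. Consequently $\Spec(\Omega;q)$ has a finite accumulation point.
\end{theorem}

\begin{proof}
Fix an integer $k\geq2$ and $0<\varepsilon<\varepsilon_0$, and choose an integer $N_0>4q+5+k$. We construct
functions $\varphi^j\in\V$ and disjoint compact intervals $I_j\subset(0,1/j)$, such that:
\begin{enumerate}
\item[(a$_j$)] $\varphi^j$ is $(N_0+j)$-flat;
\item[(b$_j$)] for each $i\leq j$, the maximum of $F_{\varphi^j}$ on $I_i$ is greater than its values at both
endpoints of $I_i$. These $j$ maxima and $F_{\varphi^j}(0)$ are pairwise distinct.
\end{enumerate}
We start with $\varphi^0=0$, for which $F_{\varphi^0}$ is constant.

Suppose that $\varphi^j$ has been constructed. Condition (b$_j$) is stable under uniformly small changes of
$F_{\varphi^j}$. So there is $\delta_j>0$ such that it holds for $F_\varphi$ whenever $\varphi\in\V$ and
$\|\varphi-\varphi^j\|_{C^2}\leq\delta_j$. Apply Lemma \ref{jets} with $N=N_0+j$ and $n=N+3$. We obtain a compact
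set $\mathcal K$ whose elements satisfy
\begin{equation}\label{cauchy}
\|\varphi'-\varphi^j\|_{C^{k+j}}<2^{-j-2}\min\{\varepsilon,\delta_0,\dots,\delta_j\}.
\end{equation}
For $0<\eta<1$, choose an $N$-flat $\varphi'\in\mathcal K$ with
$$F_{\varphi'}^{(N+1)}(0)=0,\qquad F_{\varphi'}^{(N+2)}(0)=\eta,\qquad F_{\varphi'}^{(N+3)}(0)=-1.$$
The derivatives of order $N+4$ of $F_{\varphi'}$ are bounded uniformly on $\mathcal K$. Hence, for $1\leq\xi\leq N+3$,
$$F_{\varphi'}(\eta\xi)-F_{\varphi'}(0)=\frac{\eta^{N+3}}{(N+3)!}\Big(\xi^{N+2}(N+3-\xi)+O(\eta)\Big).$$
The polynomial on the right has a positive interior maximum at $\xi=N+2$. Put $I_{j+1}=[\eta,(N+3)\eta]$.

For small $\eta$, this interval lies in $(0,1/(j+1))$ and to the left of the earlier ones. The maximum of
$F_{\varphi'}$ on it is greater than the endpoint values and greater than $F_{\varphi'}(0)$. Its distance from
$F_{\varphi'}(0)$ tends to $0$ with $\eta$. On the other hand, the earlier maxima stay at a positive
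distance from $F_{\varphi'}(0)$, uniformly on $\mathcal K$. Thus $\varphi^{j+1}=\varphi'$ satisfies
(a$_{j+1}$) and (b$_{j+1}$) when $\eta$ is small. This completes the induction.

By \eqref{cauchy}, $\varphi^j$ converges in $C^\infty(\overline D)$ to some $\varphi\in\V$. We have
$\|\varphi\|_{C^k}<\varepsilon$ and $\|\varphi-\varphi^j\|_{C^2}\leq\delta_j$ for every $j$. Therefore $F_\varphi$ has an
interior maximum point $\theta_j$ in each $I_j$, and the values $F_\varphi(\theta_j)$ are pairwise distinct.
Since $\theta_j\to0$, we also have $F_\varphi'(0)=0$.

Let $\Omega=\Omega_\varphi$ and $\theta_\infty=0$. For $1\leq j\leq\infty$, define
$$U_j(f_\varphi(z))=u[\varphi_{\theta_j}](e^{-i\theta_j}z).$$
By Lemma \ref{critical}, $U_j$ solves \eqref{LE} and $I(U_j)=F_\varphi(\theta_j)$. By Lemma \ref{reduction},
$U_j\to U_\infty$ in $H^1_0(\Omega)$, and each $U_j$ has two nodal domains, because $v[\varphi_{\theta_j}]/\omega>0$.
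As $k$ and $\varepsilon$ were arbitrary, $f_\varphi$ can be taken in any $C^\infty$ neighborhood of the identity.
The last assertion follows from \eqref{lambda}.
\end{proof}

\begin{rem}
The Lusternik--Schnirelmann eigenvalues tend to infinity. So on this domain infinitely many
$q$-eigenvalues are not among them. Moreover, the $U_j$ are critical points of $I$. Hence no
\L ojasiewicz--Simon inequality
$$|I(U)-I(U_\infty)|^{\gamma}\leq C\|I'(U)\|_{H^{-1}},\qquad\gamma>0,$$
holds in any neighborhood of $U_\infty$ in $H^1_0(\Omega)$.
\end{rem}

\section{\bf The case of even exponents}

The restriction on $q$ in Theorem \ref{main} is necessary. This follows from the classical theory of analytic
functionals \cite{FNSS,Simon}, and we include the short argument.

\begin{theorem}\label{even}
Let $q\geq4$ be an even integer and let $\Omega\subset\R^2$ be a bounded open set. Then $\Spec(\Omega;q)$ has
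finitely many points in every bounded interval.
\end{theorem}

\begin{proof}
The functional $I$ is a continuous polynomial on $H^1_0(\Omega)$. Its gradient
$U-(-\Delta)^{-1}U^{q-1}$ is a compact perturbation of the identity. Solutions of \eqref{LE} satisfy
$I(U)=(\frac12-\frac1q)\|\nabla U\|_{L^2}^2$. Hence the solutions with $I(U)\leq\Lambda$ form a compact set.

Let $U_*$ be one of them. The Hessian of $I$ at $U_*$ is Fredholm. By the analytic implicit function theorem,
all solutions near $U_*$ lie on a finite-dimensional real-analytic submanifold. They are critical points of the
restriction of $I$ to this submanifold. \L ojasiewicz's gradient inequality for this analytic function
shows that all solutions close enough to $U_*$ have energy $I(U_*)$. By compactness, there are only finitely many
energies below $\Lambda$, and \eqref{lambda} completes the proof.
\end{proof}

\end{document}
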